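\documentclass[a4paper,11pt]{amsart}
\usepackage{hyperref,latexsym}
\usepackage{enumerate}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\dd}{\mathfrak d}

\begin{document}

\title[Effective rigidity for standard-like maps]
{Effective rigidity and a Birkhoff-type theorem for standard-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study standard-like maps with a periodic $C^2$ potential. For a map having an
invariant curve of $3$-periodic orbits, we estimate from below the measure of the
non-minimizing orbits lying between this curve and its time reversal. The bound
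vanishes exactly on a two-parameter family of Suris potentials. It follows that a
map which is rationally integrable on the interval of rotation numbers $[1/3,1/2]$
is a Suris map, with no assumption of closeness, symmetry or analyticity. It also
follows that Mather's $\beta$-function determines each potential of this family up
to translation.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the integrability of standard-like maps, that is, of the
equilibrium equation of the Frenkel--Kontorova chain
\begin{equation}\label{eq:FK}
x_{n+1}-2x_n+x_{n-1}=V'(x_n),
\end{equation}
with a periodic potential $V$. We take the period to be $\pi$, which is only a choice
of scale. Suris \cite{Suris} discovered that (\ref{eq:FK}) has a first integral when
\begin{equation}\label{eq:Suris}
V'(x)=\Arg(1-z_1e^{-2ix})+\Arg(1-z_2e^{-2ix}),\qquad |z_1|,|z_2|<1.
\end{equation}
These potentials play the part which ellipses play for billiards. The counterpart of
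the Birkhoff conjecture is the question whether an annulus filled with invariant
curves forces a potential to be one of them, up to rescaling.

Our aim is to answer this question when the rotation numbers of the annulus cover
$[1/3,1/2]$. In particular, we find all standard-like maps which have no resonance
zones other than those of the fixed points. They are given by (\ref{eq:Suris}) with
$z_1=z_2$. The answer comes in an effective form: the area occupied by orbits which
are not locally minimizing controls the deviation of $V$ from this family.

The earlier results are of three kinds. Suris \cite{Suris} classified the families of
potentials having an integral of a prescribed form. Bialy and MacKay \cite{BMk} proved
that $V$ is constant if there are no conjugate points in the whole phase space, a
hypothesis which excludes every nonconstant Suris potential. The remaining results are
perturbative, see \cite{LM}, \cite{AMS}, \cite{FT}. The closest to ours is the theorem
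of Fierobe and Tsodikovich \cite{FT}, modelled on \cite{ADK}. It says that a potential
which is sufficiently $C^r$-close, for some $r\geq23$, to a Suris potential of small
eccentricity, and is rationally integrable on $[1/6,1/3]$, is itself a Suris potential.
Here $V$ is only of class $C^2$ and is not assumed to be close to anything. For
billiards, a proof of the near-boundary Birkhoff conjecture has been announced in
\cite{OAI}; it is not used below.

The strategy is taken from Bialy's paper \cite{B-away} on centrally symmetric
billiards, which builds on \cite{B0}, \cite{B-eff}, \cite{BM}, \cite{BT}. One writes an
inequality of E.~Hopf type for a non-standard generating function and integrates it
over the locally minimizing orbits lying between a curve of periodic orbits and its
reversal. The periodicity is then used to find the sign of the resulting
one-dimensional integral. The idea of inserting a weight which makes the integrable
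examples extremal is due to Bialy and Mironov \cite{BM}. Two things are new here. The
first is a generating function for (\ref{eq:FK}) for which one weight serves the whole
family $z_1=z_2$. The second is the last step. Our $3$-periodic orbits are triangles
inscribed in a circle, and the integral is expressed through the motion of their
incenter. The place of the Wirtinger inequality in \cite{B-away} is taken by a weighted
isoperimetric inequality, which we prove by counting crossings.

We now fix the notation and state the results. Let $V\in C^2(\mathbf R)$ be
$\pi$-periodic. The phase cylinder is $\mathbf A=\mathbf R^2/\mathbf Z(\pi,\pi)$, and
(\ref{eq:FK}) defines on it the map
$$
T(x,y)=(y,\,2y-x+V'(y)),
$$
which preserves the measure $d\mu=dx\,dy$. Its orbits $\{(x_n,x_{n+1})\}$ are the
critical points of the action $\sum H(x_n,x_{n+1})$, where
$H(x,y)=\frac12(y-x)^2+V(x)$. An orbit is \emph{locally minimizing} if the second
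variation
\begin{equation}\label{eq:second}
\sum_n\big[(2+V''(x_n))\,\xi_n^2-2\xi_n\xi_{n+1}\big]
\end{equation}
is non-negative on all finitely supported sequences $\{\xi_n\}$. Such orbits fill a
closed invariant set $\mathcal M\subset\mathbf A$. An orbit has \emph{conjugate points}
if (\ref{eq:second}) is degenerate on the sequences supported in some finite interval.

An \emph{invariant graph} is an invariant curve $\{y=f(x)\}$ with $f$ continuous and
$f(x+\pi)=f(x)+\pi$. By Birkhoff's theorem, every non-contractible simple invariant
curve is of this form. The rotation number of the graph is $\lim f^n(x)/(\pi n)$.
Following \cite{FT}, we call $T$ \emph{rationally integrable} on an interval if every
rational number of the interval is the rotation number of an invariant graph consisting
of periodic orbits. Mather's function $\beta_V(\rho)$ is the average action of the
minimizing orbits of rotation number $\rho$.

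For $z\in\mathbf C$, $|z|<1$, put
$$
V_z(x)=-\re\sum_{n\geq1}\frac{z^ne^{-2inx}}{n^2},\qquad\text{so that}\quad
V_z'(x)=2\Arg(1-ze^{-2ix}).
$$
This is the case $z_1=z_2=z$ of (\ref{eq:Suris}). We measure the deviation of $V$ from
this family by the \emph{defect}
$$
\dd(V)=\min_{z\in\mathbf C}\ \max_{x}\
\Big|\im\Big((1-ze^{-2ix})\,e^{-iV'(x)/2}\Big)\Big|.
$$
It is zero exactly when $V=V_z+const$ for some $|z|<1$ (Lemma \ref{lm:defect}).

Suppose that $\alpha=\{y=f(x)\}$ is an invariant graph of rotation number $1/3$
consisting of $3$-periodic orbits. Reversing time gives the invariant graph
$\bar\alpha=\{y=f^{-1}(x)+\pi\}$ of rotation number $2/3$. Let $\mathcal B$ be the
closed annulus between $\alpha$ and $\bar\alpha$, and set
$$
\mathcal M_{\mathcal B}=\mathcal M\cap\mathcal B,\qquad
\Delta_{\mathcal B}=\mathcal B\setminus\mathcal M.
$$

\begin{theorem}\label{main1}
Let $V$ be a $\pi$-periodic $C^2$ potential for which $T$ has an invariant graph
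$\alpha$ of rotation number $1/3$ consisting of $3$-periodic orbits. Then
$$
\mu(\Delta_{\mathcal B})\ \geq\ \frac{9\sqrt3}{\pi\,(3+\max V'')}\ \dd(V)^2 .
$$
\end{theorem}

The hypothesis leaves a functional freedom. Indeed, any $C^1$ diffeomorphism $f$ of
$\mathbf R$ with $f^3(x)=x+\pi$ produces such a potential, by the formula
$V'(x)=f(x)+f^{-1}(x)-2x$. Theorem \ref{main1} leads to the following classification.

\begin{theorem}\label{main2}
For a $\pi$-periodic $C^2$ potential $V$ the following are equivalent.
\begin{enumerate}[\rm (A)]
\item $V=V_z+const$ for some $|z|<1$.
\item Some open subset of $\mathbf A$ is a disjoint union of invariant graphs whose
rotation numbers cover $[1/3,1/2]$.
\item $T$ is rationally integrable on $[1/3,1/2]$.
\item $\beta_V$ is differentiable at every rational point of $[1/3,1/2]$.
\item The curve $\alpha$ exists, and no orbit in $\mathcal B$ has conjugate points.
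\end{enumerate}
When they hold, {\rm (B), (C), (D)} are true for the whole interval $(0,1)$.
\end{theorem}

\noindent{\bf Remark.} Neither endpoint of $[1/3,1/2]$ can be omitted. The potential
$k^{-2}V_z(kx)$ is rationally integrable on each interval $(j/k,(j+1)/k)$, as one sees
from the substitution $x_n\mapsto kx_n-nj\pi$. For $z\neq0$ and $k=2,3$ it is not of
the form (A).
\smallskip

The analogue of central symmetry is the condition $V(x+\pi/2)=V(x)$. Under this
condition the theorem of \cite{FT} becomes global, and a part of their interval
suffices.

\begin{corollary}\label{cor:half}
If a $C^2$ potential $V$ has period $\pi/2$ and $T$ is rationally integrable on
$[1/6,1/4]$, then $V(x)=\frac14V_z(2x)+const$ for some $|z|<1$. This is the Suris
potential {\rm(\ref{eq:Suris})} with $z_1=-z_2=\sqrt z$.
\end{corollary}

For the family $V_z$ we also obtain a global form of the local spectral rigidity
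\cite[Corollary 1]{FT}.

\begin{corollary}\label{cor:beta}
Let $V$ be a $\pi$-periodic $C^2$ potential and let $|z|<1$. If $\beta_V=\beta_{V_z}$
in a neighborhood of $[1/3,1/2]$, then $V(x)=V_z(x-x_0)$ for some $x_0$.
\end{corollary}

\section{Important tools}

Throughout the paper we write
$$
e(x)=\tfrac12V'(x),\qquad u=y-x-e(x).
$$
If $x_-,x,y$ are consecutive points of a solution of (\ref{eq:FK}), then
\begin{equation}\label{eq:u}
x-x_-=u-e(x),\qquad y-x=u+e(x).
\end{equation}
For complex numbers we put $a\cdot b=\re(\bar ab)$ and $\det(a,b)=\im(\bar ab)$.

\subsection{Invariant graphs}
The graph of $f$ is invariant if and only if $f$ is an increasing homeomorphism and
\begin{equation}\label{eq:McM}
f(x)+f^{-1}(x)=2x+V'(x),
\end{equation}
a relation which goes back to McMillan \cite{McM}. Both terms on the left are
increasing. Hence, if there is an invariant graph, then $V''\geq-2$, and $f,f^{-1}$ are
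Lipschitz with constant $2+\max V''$. Also, $f^{-1}+\pi$ is again a solution of
(\ref{eq:McM}), and its rotation number is $1-\rho$ if that of $f$ is $\rho$. The next
lemma is classical.

\begin{lemma}\label{lm:graphs}
\begin{enumerate}[\rm (a)]
\item Orbits on an invariant graph minimize the action, and so lie in $\mathcal M$.
\item Two invariant graphs with the same rational rotation number carry the same
periodic orbits.
\item Two invariant graphs with the same irrational rotation number coincide.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $U$ with $U'(x)=x-f^{-1}(x)$, and let $K(x,y)=H(x,y)+U(x)-U(y)$. By
(\ref{eq:McM}), $\partial_xK=f(x)-y$ and $\partial_yK=f^{-1}(y)-x$. So $K$ is constant
on the graph and strictly larger off it. Along a segment, $\sum H$ and $\sum K$ differ
only by boundary terms, which gives (a). If the rotation number is $m/k$, these terms
have the same value for all sequences with $x_{n+k}=x_n+m\pi$. Therefore the periodic
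orbits on the graph are exactly the sequences of least action in this class, which
gives (b). Part (c) follows from (a), since the minimizing configurations with a given
irrational rotation number are totally ordered \cite[\S4]{Bangert}.
\end{proof}

\subsection{Non-standard generating function}\label{sub:gen}
This subsection explains the origin of the function $F$ below. Consider the symplectic
coordinates $\psi=(x+y)/2$, $p=y-x$. If $V''\geq-2$, we can define $W$ by
$W'(2x+e(x))=e(x)$. By (\ref{eq:u}), the map $T$ is generated in these coordinates by
$$
S(\psi_0,\psi_1)=\tfrac12(\psi_1-\psi_0)^2+W(\psi_0+\psi_1).
$$
For $V=V_z$ the first integral is $\cos p-\re(\bar ze^{2i\psi})$, see Section
\ref{sec:main2}. The $\psi$-component of its Hamiltonian vector field is $\pm\sin p$,
and \emph{does not depend on $z$}. This suggests testing the second variation of $S$ on
the field $\sin p$ for an arbitrary potential. The outcome is
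$$
S_{11}\sin^2p_0+2S_{12}\sin p_0\sin p_1+S_{22}\sin^2p_1=4F,
$$
where $p_0=u-e$, $p_1=u+e$, and
\begin{equation}\label{eq:F}
F(x,y)=\sin^2u\,\cos^2e(x)\ \frac{e'(x)}{2+e'(x)}+\cos^2u\,\sin^2e(x).
\end{equation}
Since $e'\geq-1$, we have $F\geq-1$.

\subsection{Function $\omega$ and an inequality}
We first recall the discrete version of Hopf's construction (see \cite{MMS},
\cite{B0}, \cite{BMk}).

\begin{lemma}\label{lm:nu}
Along an orbit in $\mathcal M$ the form {\rm(\ref{eq:second})} is positive definite.
There is a measurable function $\nu>0$ on $\mathcal M$ such that, for $w=(x,y)$,
\begin{equation}\label{eq:Riccati}
\nu(w)+\frac1{\nu(T^{-1}w)}=2+V''(x).
\end{equation}
\end{lemma}

\begin{proof}
If the non-negative form (\ref{eq:second}) vanishes on $\xi$, then
$\xi_{n+1}+\xi_{n-1}=(2+V''(x_n))\xi_n$ for all $n$. Having finite support, $\xi$ is
zero.

For $w=(x_0,x_1)$, let $D_{m,k}>0$ be the determinant of the form on the indices
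$m,\dots,k$, with $D_{m,m-1}=1$. Put $\nu_0=0$ and $\nu_k(w)=D_{2,k}/D_{1,k}$ for
$k\geq1$. Expansion of the determinant gives
$$
\nu_k(w)+\frac1{\nu_{k+1}(T^{-1}w)}=2+V''(x_0).
$$
It follows by induction that $\nu_k$ increases with $k$. It is bounded by
$2+V''(x_0)$, and we take $\nu=\lim\nu_k$.
\end{proof}

Now define on $\mathcal M$
$$
\omega(x,y)=\sin^2(y-x)\ \frac{\nu(x,y)-1}{\nu(x,y)+1},\qquad |\omega|\leq1.
$$
The fraction is half the slope $dp/d\psi$ of the invariant line $dy=\nu\,dx$.

\begin{proposition}\label{prop:ineq}
At every point $w\in\mathcal M$ we have $\ \omega(w)-\omega(T^{-1}w)\leq2F(w)$.
\end{proposition}

\begin{proof}
Let $\nu=\nu(w)$, $\lambda=1/\nu(T^{-1}w)$, $A=\sin(u-e)$ and $B=\sin(u+e)$. By
(\ref{eq:Riccati}), $(1+\nu)+(1+\lambda)=2(2+e')$. Using (\ref{eq:u}) and the
Cauchy--Schwarz inequality, we get
$$
\omega(w)-\omega(T^{-1}w)=A^2+B^2-2\Big(\frac{B^2}{1+\nu}+\frac{A^2}{1+\lambda}\Big)
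\leq A^2+B^2-\frac{(A+B)^2}{2+e'}.
$$
The right hand side equals $2F$, because $A+B=2\sin u\cos e$ and
$A^2+B^2=2\sin^2u\cos^2e+2\cos^2u\sin^2e$.
\end{proof}

\subsection{The defect and a family of chords}
To $x\in\mathbf R$ we attach a unit vector and a line:
$$
n(x)=i\,e^{i(2x+e(x))},\qquad
L(x)=\{z\in\mathbf C:\ z\cdot n(x)=-\sin e(x)\}.
$$
The line $L(x)$ passes through the point $e^{2ix}$ of the unit circle. Since
$$
\im\big((1-ze^{-2ix})e^{-ie(x)}\big)=-\sin e(x)-z\cdot n(x),
$$
the defect $\dd(V)$ is the radius of the smallest closed disc meeting all the lines
$L(x)$. The minimum exists because $n(x)$ runs through the whole circle.

\begin{lemma}\label{lm:defect}
$\dd(V)=0$ if and only if $V=V_z+const$ for some $|z|<1$.
\end{lemma}

\begin{proof}
Clearly $\dd(V_z)=0$. If $\dd(V)=0$, then for some $z$ the function $e(x)$ agrees
modulo $\pi$ with the argument of $1-ze^{-2ix}$, wherever this number is not zero. If
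$|z|>1$, the argument changes by $-2\pi$ over a period. If $|z|=1$, it changes by
$-\pi$ between consecutive zeros. Both are impossible for the continuous periodic
function $e$. So $|z|<1$ and $e=\Arg(1-ze^{-2ix})+k\pi$. Comparing mean values gives
$k=0$.
\end{proof}

\subsection{Properties of the invariant curve of $3$-periodic orbits}\label{sub:3}
Let $\alpha=\{y=f(x)\}$ with $f^3(x)=x+\pi$. By (\ref{eq:McM}),
$$
G(x):=x+f(x)+f^2(x)=3x+V'(x)+\pi .
$$
Thus $G$ is a $C^1$ diffeomorphism with $G'\geq1$, and $G(f(x))=G(x)+\pi$. We
parametrize the orbits on $\alpha$ by
$$
x_j(s)=G^{-1}\big(s+(j-1)\pi\big),\qquad j\in\mathbf Z,
$$
and denote $d/ds$ by a dot. Then
$$
x_{j+1}=f(x_j),\quad x_{j+3}=x_j+\pi,\quad x_j(s+\pi)=x_{j+1}(s),\quad x_1+x_2+x_3=s.
$$
Introduce
\begin{gather*}
t_j=\dot x_j,\qquad q_j=x_{j+2}-x_{j+1},\qquad e_j=e(x_j),\\
n_j=n(x_j),\qquad L_j=L(x_j),\qquad M_j=e^{i(x_{j+1}+x_{j+2})}.
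\end{gather*}
These quantities depend only on $j$ modulo $3$, and the shift $s\mapsto s+\pi$ replaces
$j$ by $j+1$. From now on $\sum$ denotes summation over $j=1,2,3$. We have $t_j>0$,
$q_j>0$, and
\begin{equation}\label{eq:basic}
\sum t_j=1,\quad \sum q_j=\pi,\quad e_j=\frac{q_{j+2}-q_{j+1}}2,\quad
e'(x_j)=\frac{1-3t_j}{2t_j}.
\end{equation}
The last relation is $t_j=1/G'(x_j)$. Moreover, $n_j=e^{i\varphi_j}$ with
\begin{equation}\label{eq:phi}
\varphi_j=2x_j+e_j+\frac\pi2=x_j+\frac{x_{j+1}+x_{j+2}}2=\frac{s+(j-1)\pi+x_j}2 .
\end{equation}
Finally, we define a $\pi$-periodic $C^1$ curve and the components of its velocity:
$$
P(s)=M_1+M_2+M_3,\qquad \zeta_j=\dot P\cdot n_j .
$$

\noindent{\bf Remark.} The points $e^{2ix_j}$ form a triangle inscribed in the unit
circle. Its angles are $q_j$, the points $M_j$ are the midpoints of the opposite arcs,
the lines $L_j$ are the bisectors, and $P$ is the incenter. For $V=V_z$ one has
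$P\equiv z$, and the triangles are those of the Chapple--Euler porism.
\smallskip

We shall use the abbreviations
$$
a_j=\sin q_j,\qquad b_j=\cos q_j,\qquad c_j=\cos e_j,\qquad \sigma_j=\sin(q_j/2).
$$

\begin{lemma}\label{lm:P}
The point $P$ lies on $L_1,L_2,L_3$, and
\begin{align}
&\zeta_j=(1+t_j)\sigma_j-(1-t_j)c_j,\label{eq:zeta}\\
&\det(P,\dot P)=2-\sum(1+t_j)b_j,\label{eq:det}\\
&\sum a_j\zeta_j^2=\tfrac12|\dot P|^2\sum a_j.\label{eq:iso}
\end{align}
\end{lemma}

\begin{proof}
From (\ref{eq:phi}) we get
$$
M_j=ie^{ie_j}n_j,\qquad M_{j+1}=-e^{iq_j/2}n_j,\qquad M_{j+2}=e^{-iq_j/2}n_j.
$$
Hence $P\cdot n_j=-\sin e_j$, that is, $P\in L_j$. Next, $\dot P=i\sum(1-t_j)M_j$, and
so
$$
\dot P\cdot n_j=-(1-t_j)c_j+(2-t_{j+1}-t_{j+2})\sigma_j.
$$
This is (\ref{eq:zeta}). Since $M_j\cdot M_{j+1}=-b_{j+2}$, we have
$$
\det(P,\dot P)=\sum(1-t_j)\,P\cdot M_j=\sum(1-t_j)(1-b_{j+1}-b_{j+2}),
$$
which reduces to (\ref{eq:det}). Lastly, (\ref{eq:phi}) gives $n_2^2=-e^{iq_3}n_1^2$
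and $n_3^2=-e^{-iq_2}n_1^2$. Therefore
$$
\sum a_jn_j^2=(a_1-a_2b_3-a_3b_2)\,n_1^2=0.
$$
Now (\ref{eq:iso}) follows from the formula
$2(v\cdot n)^2=|v|^2+\re(\bar v^2n^2)$, valid for $|n|=1$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

The set $\mathcal M_{\mathcal B}$ is invariant and has finite measure, and $\omega$ is
bounded. So, when we integrate the inequality of Proposition \ref{prop:ineq} over
$\mathcal M_{\mathcal B}$, the left hand side disappears and we are left with
$\int_{\mathcal M_{\mathcal B}}F\,d\mu\geq0$. Since $F\geq-1$, it follows that
\begin{equation}\label{eq:lower}
I:=\int_{\mathcal B}F\,d\mu\ \geq\ \int_{\Delta_{\mathcal B}}F\,d\mu\ \geq\
-\mu(\Delta_{\mathcal B}).
\end{equation}
The opposite estimate is the subject of the next section. It uses only the existence
of $\alpha$.

\begin{theorem}\label{thm:I}
The integral $I$ satisfies
$$
I\leq-\frac18\int_0^\pi(\sin q_1+\sin q_2+\sin q_3)\,|\dot P|^2\,ds .
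$$
\end{theorem}

It remains to compare the right hand side with the defect. Put
$\kappa=3+\max V''\geq3$. Since $\pi=G(x_{j+2})-G(x_{j+1})\leq\kappa q_j$, each angle
$q_j$ lies between $\pi/\kappa$ and $\pi-2\pi/\kappa$. By the concavity of the sine on
$[0,\pi/3]$,
$$
\sum\sin q_j\geq3\sin\frac\pi\kappa\geq\frac{9\sqrt3}{2\kappa}.
$$
Let $\ell=\int_0^\pi|\dot P|\,ds$. The closed curve $P$ lies in a disc of radius
$\ell/4$, centered at the midpoint of two points which divide the curve into arcs of
equal length. By Lemma \ref{lm:P}, every line $L(x)$ meets this curve. Hence
$\dd(V)\leq\ell/4$, and
$$
\int_0^\pi|\dot P|^2ds\geq\frac{\ell^2}\pi\geq\frac{16}\pi\,\dd(V)^2.
$$
Together with (\ref{eq:lower}) and Theorem \ref{thm:I}, this gives
$$
\mu(\Delta_{\mathcal B})\geq-I\geq
\frac18\cdot\frac{9\sqrt3}{2\kappa}\cdot\frac{16}{\pi}\,\dd(V)^2
=\frac{9\sqrt3}{\pi\kappa}\,\dd(V)^2,
$$
and Theorem \ref{main1} is proved. \qed

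\section{Proof of Theorem \ref{thm:I}}

There are three steps. We first sum the integrand over the three points of each
periodic orbit. Then we integrate by parts, after which the only term without a sign
is the area enclosed by the incenter. Finally, we estimate this area.

\medskip
\underline{Step 1. Symmetrization.}

Let $q(x)=f^2(x)-f(x)$. By (\ref{eq:McM}), in the coordinates $(x,u)$ we have
$$
\mathcal B=\{\,|u-\pi/2|\leq q(x)/2\,\},\qquad d\mu=dx\,du.
$$
Integration of (\ref{eq:F}) with respect to $u$ gives
$$
2I=\int_0^\pi\Big[(q+\sin q)\cos^2e\ \frac{e'}{2+e'}+(q-\sin q)\sin^2e\Big]dx .
$$
As $s$ runs over $[0,\pi]$, the points $x_1,x_2,x_3$ together cover one period exactly
once. So, by (\ref{eq:basic}),
\begin{equation}\label{eq:Isym}
2I=\int_0^\pi\sum\Big[(q_j+a_j)\,c_j^2\,\frac{t_j(1-3t_j)}{1+t_j}
+(q_j-a_j)(1-c_j^2)\,t_j\Big]ds .
\end{equation}

\medskip
\underline{Step 2. Integration by parts.}

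\begin{proposition}\label{prop:identity}
The following identity holds:
$$
2I=\frac\pi2\int_0^\pi\det(P,\dot P)\,ds
-\int_0^\pi\sum(q_j+a_j)\frac{\zeta_j^2}{1+t_j}\,ds .
$$
\end{proposition}

\begin{proof}
By (\ref{eq:zeta}),
$$
\frac{c_j^2\,t_j(1-3t_j)+\zeta_j^2}{1+t_j}
=(c_j-\sigma_j)^2+t_j(\sigma_j^2+2c_j\sigma_j-2c_j^2).
$$
Substituting this into (\ref{eq:Isym}), we obtain
\begin{equation}\label{eq:AB}
2I+\int_0^\pi\sum(q_j+a_j)\frac{\zeta_j^2}{1+t_j}\,ds
=\int_0^\pi\sum(q_jA_j+a_jB_j)\,ds,
\end{equation}
where
\begin{align*}
A_j&=(c_j-\sigma_j)^2+t_j(1+\sigma_j^2+2c_j\sigma_j-3c_j^2),\\
B_j&=(c_j-\sigma_j)^2+t_j(\sigma_j^2+2c_j\sigma_j-c_j^2-1).
\end{align*}
We write the next formulas for $j=1$; the others are obtained by cyclic permutation.
Since $c_1=\cos\frac{q_2-q_3}2$ and $\sigma_1=\cos\frac{q_2+q_3}2$,
$$
2c_1^2=1+b_2b_3+a_2a_3,\qquad 2\sigma_1^2=1+b_2b_3-a_2a_3,\qquad
2c_1\sigma_1=b_2+b_3 .
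$$
Hence
\begin{align*}
A_1&=(1-b_2)(1-b_3)+t_1(b_2+b_3-b_2b_3-2a_2a_3),\\
B_1&=(1-b_2)(1-b_3)+t_1(b_2+b_3-1-a_2a_3).
\end{align*}
Put $N_1=a_3-a_2-\sin(q_3-q_2)$. We claim that
\begin{equation}\label{eq:claims}
2A_j=\det(P,\dot P)-\dot N_j,\qquad\quad 2\sum a_jB_j+\sum\dot q_jN_j=0 .
\end{equation}

To check the first identity, note that $\dot q_1=t_3-t_2$, $\dot q_2=t_1-t_3$ and
$\dot q_3=t_2-t_1$. With $C=\cos(q_3-q_2)=b_2b_3+a_2a_3$, this gives
$$
\dot N_1=b_3(t_2-t_1)+b_2(t_3-t_1)-C(1-3t_1).
$$
Then, by (\ref{eq:det}) and $t_2+t_3=1-t_1$,
$$
\det(P,\dot P)-\dot N_1=2-2(1-t_1)(b_2+b_3)+(C-b_1)-t_1(b_1+3C).
$$
This equals $2A_1$, since $b_1=a_2a_3-b_2b_3$.

For the second identity we use two consequences of $\sum q_j=\pi$:
$$
\sum a_j(b_{j+1}+b_{j+2})=\sum a_j,\qquad \sum a_jb_{j+1}b_{j+2}=a_1a_2a_3.
$$
They give $\sum a_j(1-b_{j+1})(1-b_{j+2})=a_1a_2a_3$. As $\sum t_j=1$, it follows that
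$$
\sum a_jB_j=\sum t_ja_j(b_{j+1}+b_{j+2}-1).
$$
On the other hand, $\sum\dot q_jN_j=\sum t_j(N_{j+1}-N_{j+2})$, and
\begin{align*}
N_2-N_3&=2a_1-\sin(q_1+q_2)-\sin(q_1-q_2)-\sin(q_1+q_3)-\sin(q_1-q_3)\\
&=2a_1(1-b_2-b_3).
\end{align*}
This proves (\ref{eq:claims}).

From (\ref{eq:claims}) and $\sum q_j=\pi$ we get
$$
\sum(q_jA_j+a_jB_j)=\frac\pi2\det(P,\dot P)-\frac12\,\frac d{ds}\sum q_jN_j .
$$
The function $\sum q_jN_j$ is $\pi$-periodic, so the proposition follows from
(\ref{eq:AB}).
\end{proof}

\medskip
\underline{Step 3. An isoperimetric inequality.}

The weights $q_j+a_j$ in Proposition \ref{prop:identity} can be arbitrarily small, so
the ordinary Wirtinger inequality for $P$ does not suffice. We use the following
substitute.

\begin{proposition}\label{prop:area}
The curve $P$ satisfies
$$
\frac\pi2\int_0^\pi\det(P,\dot P)\,ds\ \leq\
\int_0^\pi\sum q_j\,\frac{\zeta_j^2}{1+t_j}\,ds .
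$$
\end{proposition}

\begin{proof}
We write both sides as integrals over the plane and compare the integrands. Let $w(z)$
be the winding number of the closed curve $P|_{[0,\pi]}$ about $z$. The left hand side
is $\pi\int w\,dA$, where $dA$ is the area element.

For the right hand side we use a tangent sweep (compare \cite{AM}). Consider the $C^1$
maps
$$
\Phi_j(s,\tau)=P(s)+\tau\,in_j(s),\qquad 0<s<\pi,\quad \tau\in\mathbf R,\quad j=1,2,3,
$$
which parametrize the moving lines $L_j(s)$. The Jacobian of $\Phi_j$ is
$\zeta_j-\tau\dot\varphi_j$, and $\dot\varphi_j=(1+t_j)/2$ by (\ref{eq:phi}). Let
$\Omega_j$ be the set of $(s,\tau)$ with $\tau$ strictly between $0$ and
$\zeta_j/\dot\varphi_j$, and put
$$
Q(z)=\sum_{j=1}^3\ \ \sum_{(s,\tau)\in\Omega_j,\ \Phi_j(s,\tau)=z}q_j(s)\ \geq0 .
$$
The integral of $|\zeta_j-\tau\dot\varphi_j|$ over this range of $\tau$ is
$\zeta_j^2/(2\dot\varphi_j)$. So the area formula gives
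$$
\int Q\,dA=\int_0^\pi\sum q_j\,\frac{\zeta_j^2}{1+t_j}\,ds .
$$
It is therefore enough to show that $Q(z)\geq\pi w(z)$ for almost every $z$.

Fix a point $z$ which is not on the curve $P$, is not on the lines $L_j(0)$, and is a
regular value of $\Phi_1,\Phi_2,\Phi_3$. By Sard's theorem, almost every point
qualifies. Let $\theta(s)$ be a continuous argument of $z-P(s)$, so that
$\theta(\pi)=\theta(0)+2\pi w$, where $w=w(z)$. For $j\in\mathbf Z$ set
$$
\chi_j=\varphi_j+\frac\pi2-j\pi=\frac{s+x_j-j\pi}{2}.
$$
Then
\begin{equation}\label{eq:chi}
\chi_{j+1}<\chi_j,\qquad \chi_{j+3}=\chi_j-\pi,\qquad \chi_j(s+\pi)=\chi_{j-2}(s).
\end{equation}
Thus the numbers $\chi_j$ list, in decreasing order, all the direction angles of the
lines $L_1,L_2,L_3$. In particular, $z$ lies on one of these lines exactly when
$\theta=\chi_j$ for some $j\in\mathbf Z$. We call such a moment a \emph{crossing}.

At a crossing, $z=P+\tau in_j$ with $\tau\neq0$. There $\dot\theta=\zeta_j/\tau$, and
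$$
\dot\theta-\dot\chi_j=\frac{\zeta_j-\tau\dot\varphi_j}{\tau}.
$$
By the choice of $z$ this is not zero, so there are finitely many crossings. It is
positive exactly when $\tau$ is strictly between $0$ and $\zeta_j/\dot\varphi_j$. Hence
$Q(z)$ is the sum of the angles $q_j$ over those crossings at which $\theta$ overtakes
$\chi_j$.

Away from the crossings, define an integer $J(s)$ and a function $\Psi(s)$ by
$$
\chi_{J}<\theta<\chi_{J-1},\qquad \Psi(s)=x_{J(s)+1}(s).
$$
Between crossings $\Psi$ increases, since all $x_j$ do. When $\theta$ overtakes
$\chi_j$, the index $J$ passes from $j+1$ to $j$, and $\Psi$ drops by
$x_{j+2}-x_{j+1}=q_j$. At the other crossings $\Psi$ jumps up. Consequently
$$
\Psi(\pi)-\Psi(0)\geq-Q(z).
$$
On the other hand, (\ref{eq:chi}) gives $J(\pi)=J(0)+2-6w$, and so
$$
\Psi(\pi)=x_{J(\pi)+2}(0)=x_{J(0)+4-6w}(0)=\Psi(0)+\pi-2\pi w .
$$
We conclude that $Q(z)\geq(2w-1)\pi$. For $w\geq1$ this is at least $\pi w$. For
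$w\leq0$ the inequality $Q(z)\geq\pi w$ is trivial.
\end{proof}

We can now finish the proof of Theorem \ref{thm:I}. Propositions \ref{prop:identity}
and \ref{prop:area}, the bound $t_j\leq1$ and formula (\ref{eq:iso}) give
$$
2I\leq-\int_0^\pi\sum\frac{a_j\zeta_j^2}{1+t_j}\,ds
\leq-\frac12\int_0^\pi\sum a_j\zeta_j^2\,ds
=-\frac14\int_0^\pi|\dot P|^2\sum a_j\,ds. \qed
$$

\section{Proof of Theorem \ref{main2} and of the corollaries}\label{sec:main2}

\begin{proof}[Proof of Theorem \ref{main2}]
(A)$\Rightarrow$(B). This is essentially Suris's computation \cite{Suris}. For $V=V_z$
put $R(x)=|1-ze^{-2ix}|$. Then
$$
E(x,y):=\cos(y-x)-\re\big(\bar ze^{i(x+y)}\big)=R(x)\cos u .
$$
The function $E$ is symmetric in $x,y$ and even in $u$, so it is a first integral by
(\ref{eq:u}). For $|c|<1-|z|$, the level $\{E=c\}$ is a disjoint union of graphs. One
of them is the graph of
$$
f_c(x)=x+e(x)+\arccos\big(c/R(x)\big).
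$$
The map $T$ permutes these graphs, and for $z=0$ it preserves that of $f_c$. By
continuity the same is true on the whole connected set of parameters $(z,c)$. The
graphs of the $f_c$ are disjoint and fill an open annulus.

As $c\to1-|z|$, the maps $f_c$ converge uniformly to a map with a fixed point, because
$e=0$ where $R=1-|z|$. So the rotation number tends to $0$. Similarly, it tends to $1$
as $c\to|z|-1$. Hence (B) holds for the whole interval $(0,1)$.

(B)$\Rightarrow$(C). Let a leaf $f$ have rotation number $m/k$, so that
$f^k(x')=x'+m\pi$ for some $x'$. Suppose that $f^k(x'')>x''+m\pi$ for some $x''$. Take
the leaf $g<f$ through a point slightly below $(x'',f(x''))$. By the continuity of
$T^k$ we have $g^k(x'')>x''+m\pi$, while $g^k(x')<x'+m\pi$. Thus $g$ also has rotation
number $m/k$. This contradicts Lemma \ref{lm:graphs}(b), since the leaves are disjoint.
The inequality $f^k(x'')<x''+m\pi$ is excluded in the same way. So every leaf with a
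rational rotation number consists of periodic orbits.

(C)$\Leftrightarrow$(D). This is Mather's theorem: $\beta_V$ is differentiable at a
rational number if and only if there is an invariant graph of periodic orbits with that
rotation number. See \cite{Mather} and \cite[Theorem 1.3.7]{Siburg}.

(C)$\Rightarrow$(E). Using $f\mapsto f^{-1}+\pi$, we obtain a graph $f_\rho$ of
periodic orbits for every rational $\rho\in[1/3,2/3]$. These graphs are disjoint and
are ordered by $\rho$. Let $(x,y)\in\mathcal B$ lie on none of them, and put
$$
f_-=\sup\{f_\rho:\ f_\rho(x)<y\},\qquad f_+=\inf\{f_\rho:\ f_\rho(x)>y\}.
$$
All the $f_\rho^{\pm1}$ have a common Lipschitz constant, so $f_\pm$ are invariant
graphs. They have the same rotation number. Lemma \ref{lm:graphs}(b),(c) shows that
$f_-=f_+$, and so $(x,y)$ lies on this graph. Thus every point of $\mathcal B$ lies on
an invariant graph, and $\mathcal B\subset\mathcal M$. By Lemma \ref{lm:nu} there are
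no conjugate points.

(E)$\Rightarrow$(A). Fix a finite interval of indices. The corresponding form
(\ref{eq:second}) is non-degenerate on the connected set $\mathcal B$, and it is
positive definite on $\alpha$. Hence it is positive definite on all of $\mathcal B$. So
$\Delta_{\mathcal B}$ is empty, and Theorem \ref{main1} gives $\dd(V)=0$. It remains to
apply Lemma \ref{lm:defect}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:half}]
If $f$ is an invariant graph of periodic orbits, then so is $f(x+\pi/2)-\pi/2$. By
Lemma \ref{lm:graphs}(b) the two coincide. Therefore $2f(x/2)$ is an invariant graph of
periodic orbits for the $\pi$-periodic potential $4V(x/2)$, with twice the rotation
number. This potential satisfies (C).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:beta}]
By Theorem \ref{main2}, $\beta_{V_z}$ is differentiable at the rational points of
$(0,1)$. Hence $V$ satisfies (D), and $V=V_{z'}+const$. Changing the argument of $z'$
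translates the potential. So it suffices to show that
$\beta_{V_r}(1/2)-\beta_{V_r}(1/3)$ is strictly increasing in $r\in[0,1)$. This gives
$|z'|=|z|$, and then the constant must be zero.

The derivative in $r$ of the action of a periodic orbit is the sum, over the orbit, of
$$
\partial_rV_r(x)=r^{-1}\log|e^{2ix}-r|,
$$
because the orbit is a critical point. For rotation number $1/2$ we use the orbit
$\{0,\pi/2\}$, which lies on the graph $f_0$. It gives
$$
\frac{d}{dr}\beta_{V_r}(1/2)=\frac{\log(1-r^2)}{2r}.
$$
For rotation number $1/3$ we use the orbit $x_j(s)$ with $s$ fixed. With $X=e^{2ix}$
we have $e^{2iG(x)}=X(X-r)^2(1-rX)^{-2}$. So the three points $e^{2ix_j}$ are the roots
of the monic cubic $X(X-r)^2-e^{2is}(1-rX)^2$. Its value at $X=r$ shows that
$\prod|e^{2ix_j}-r|=(1-r^2)^2$, and hence
$$
\frac{d}{dr}\beta_{V_r}(1/3)=\frac{2\log(1-r^2)}{3r}.
$$
The difference of the two derivatives is $-\log(1-r^2)/(6r)$, which is positive for
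$0<r<1$.
\end{proof}

\section{Discussion}

Theorem \ref{main2} does not characterize the whole family (\ref{eq:Suris}). The
potentials with $z_1\neq z_2$ fail its hypotheses, and only those with $z_1=-z_2$ are
recovered, in Corollary \ref{cor:half}. We do not know whether rational integrability
on $(0,1/2)$, or on $[1/6,1/3]$, implies (\ref{eq:Suris}) with no assumption of
symmetry or closeness. The obstacle for the present method is that the corresponding
annulus is not bounded by a curve of low period and its reversal.

We also do not know the best exponent of the defect in Theorem \ref{main1}. Near an
integrable map the width of a resonance zone is of the order of the square root of the
perturbation, so one may expect that the exponent $2$ can be lowered.

Finally, the proof of Proposition \ref{prop:area} uses only the order of the bisectors
and the monotone motion of the vertices. It may be worth trying the same count for
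other twist maps in which Hopf's method leads to a degenerate weight.

\end{document}
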